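\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\na}{\nabla}
\newcommand{\eL}{\epsilon_{\parallel}}
\newcommand{\eT}{\epsilon_{\perp}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Phase Transitions in the Two Dimensional Dipole Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Coulomb dipole gas on $\Z^2$ at arbitrary activity and temperature, where its sine-Gordon action need not be convex. The main result, Theorem 1.4, is that the gas has phase transitions. At large activity its dielectric constant is a discontinuous function of the temperature. At low temperature the dielectric constant computed from dipole fluctuations is a discontinuous function of the activity. Beyond these transitions the two constants differ. In the dense cold phase charge-charge correlations are far from Gaussian, although the field still scales to a Gaussian free field. The work of Dimock-Hurd, Conlon-Spencer and Conlon-Dabkowski concerns small activity. We replace convexity by inequalities of Ginibre type, and obtain the jumps by averaging over the paths of a tree attached to a plane rotator model.
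\end{abstract}

\maketitle

\section{Introduction}
Suppose that $\xi$ is a random vector in $\R^n$ with an even law $\mu$, and that $X$ is a real linear function of $\xi$. When $\mu$ is uniformly log concave, the Brascamp-Lieb inequality \cite{bl} bounds the Laplace transform of $X$ by that of a Gaussian. This bound underlies the theory of the dipole gas in \cite{ns,cs,cd}, and is not available at large activity. We use a different positivity property, which goes back to Ginibre \cite{gin}. Let $\xi'$ be an independent copy of $\xi$. We call $\mu$ a {\it Ginibre measure} if
\be\label{A1}
E\big[F(\xi+\xi')\overline{F(\xi-\xi')}\big]\ \ge\ 0\quad\text{whenever }E|F(\xi+\xi')|^2<\infty .
\ee
Let $\mathcal K\subset\R^n$ be a subspace and $Y$ the projection of $\xi$ on $\mathcal K^\perp$. The {\it restriction} of $\mu$ to $\mathcal K$ is the weak limit as $\lambda\to\infty$, if it exists, of the probability measures $\mu_\lambda\propto e^{-\lambda|Y|^2}\mu$. We write $E_{\mathcal K}$ for its expectation. For a positive continuous density with exponential decay, this is ordinary conditioning on $Y=0$. Restricting a Ginibre measure lowers $Ee^X$, and this fact takes the place of the Brascamp-Lieb inequality. Moreover, if the real linear functions $X_1,\dots,X_m$ all agree on $\mathcal K$, then
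\be\label{B1}
|EZ|\ \le\ E_{\mathcal K}[\cos X_1]\ E|Z|\quad\text{for }Z=\sum_{j=1}^mc_je^{iX_j},\quad c_j\in\C .
\ee
This is a form of the inequality of Messager, Miracle-Sol\'e and Pfister \cite{mmp}.

We apply these inequalities to gradient fields on $\Z^2$. A continuous function $w:\R\to(0,\infty)$ is an {\it admissible weight} if it decays faster than every exponential and is proportional to the density of a Ginibre measure. For a finite set of edges $\Gamma$, let $\langle\cdot\rangle_\Gamma$ be the expectation for the real field $\phi$ with density proportional to
\be\label{C1}
\prod_{e\in\Gamma}w(\na\phi(e)) .
\ee
The boundary condition is free, and $\phi$ is defined up to a constant on each component of $\Gamma$. We regard $h:\Z^2\to\C^2$ as a function on the edges $(x,x+\mathbf e_i)$, and put $[h,\na\phi]_\Gamma=\sum_{e\in\Gamma}h(e)\na\phi(e)$. A set $U\subset\Z^2$ also stands for the set of edges $(x,x+\mathbf e_i)$ with $x\in U$. Let $Q_L=\{0,\dots,L-1\}^2$. We shall see in \S2 that $\langle\cdot\rangle_\Gamma$ has a limit $\langle\cdot\rangle$ as $\Gamma$ increases to $\Z^2$, that the limit
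\be\label{D1}
s\ =\ s(w)\ =\ \lim_{L\to\infty}L^{-2}\big\langle[\mathbf e_1,\na\phi]_{Q_L}^2\big\rangle_{Q_L}
\ee
exists, and that $s$ is a second derivative of the bulk free energy:
\be\label{E1}
\lim_{L\to\infty}L^{-2}\log\big\langle e^{[c,\na\phi]_{Q_L}}\big\rangle_{Q_L}\ =\ \tfrac12s|c|^2+o(|c|^2)\quad\text{as }c\to0\text{ in }\R^2 .
\ee

Our first theorem says that $s$ also governs the fluctuations in infinite volume. For $h_R:\Z^2\to\R^2$ we write $h_R\to H$ if $h_R$ is supported in $[-CR,CR]^2$, $|h_R|\le C/R$, and $Rh_R(\lfloor Ry\rfloor)\to H(y)$ in $L^2(\R^2,\R^2)$ as $R\to\infty$. Let $P$ be the orthogonal projection of $L^2(\R^2,\R^2)$ onto gradients.

\begin{theorem}
If $w$ is admissible and $h_R\to H$, then under $\langle\cdot\rangle$ the variable $[h_R,\na\phi]$ converges in law to a centered Gaussian with variance $s\|PH\|_2^2$.
\end{theorem}

For point charges a second constant enters. Define the dual weight and its coefficient by
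\be\label{F1}
w^*(t)\ =\ \int_\R e^{it\tau/2\pi}w(\tau)\,d\tau,\qquad s^*=s(w^*) .
\ee
Note that $w^{**}$ is proportional to $w$.

\begin{theorem}
Assume $w$ and $w^*$ are admissible. Then $ss^*\ge4\pi^2$, and as $|x|\to\infty$,
\be\label{G1}
\langle(\phi(x)-\phi(0))^2\rangle\ =\ (s/\pi+o(1))\log|x| ,
\ee
\be\label{H1}
|x|^{-s\rho^2/2\pi+o(1)}\ \le\ \big\langle e^{i\rho(\phi(x)-\phi(0))}\big\rangle\ \le\ |x|^{-2\pi\rho^2/s^*+o(1)},\qquad\rho\in\R .
\ee
\end{theorem}

In the Gaussian case $ss^*=4\pi^2$, and the two exponents in \eqref{H1} agree.

The next theorem excludes an interval of values of $s$ when $w$ contains a strong periodic factor. Let $u$ be a $2\pi$ periodic function such that $u_\delta(t)=u(t)e^{-\delta t^2}$ is admissible for all $\delta>0$. Let $g_u(x)$ be the expectation of $\cos(\theta(x)-\theta(0))$ for the rotator model with edge weight $u$, in the infinite volume limit with free boundary conditions. We say that $w$ {\it dominates} $w'$ if for some $m\ge0$ there is a Ginibre measure on $\R\times\Z^m$, with a continuous density $W$, such that
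\be\label{I1}
\sum_{n\in\Z^m}W(t,n)\ \propto\ w'(t),\qquad W(t,0)\ \propto\ w(t) .
\ee
In particular an admissible weight dominates itself.

\begin{theorem}
Let $w,w_0$ be admissible, and assume $w$ dominates $w_0u^2$. Then $\langle\cos(\phi(x)-\phi(0))\rangle\ge g_u(x)$. If $g_u(x)\ge c(1+|x|)^{-\eta}$ for some $c>0$ and $0<\eta<1/4$, then
\be\label{J1}
\text{either}\quad s(w)\le2\pi\eta\quad\text{or}\quad s(w)\ge1/2 .
\ee
\end{theorem}

The dipole gas at inverse temperature $\beta>0$ and activity $z\ge0$ has the weight
\be\label{K1}
w(t)\ =\ \exp\Big[-\frac{t^2}{2\beta}+z\cos t\Big] .
\ee
This is the model of \cite{cd}, with $\varepsilon=\beta$ and $a=\beta z$. Its action is uniformly convex only for $\beta z<1$. The expansion $e^{z\cos t}=\sum_nI_n(z)e^{int}$ in Bessel functions gives the gas itself. The net number $n(e)\in\Z$ of dipoles on each edge has the weight
\be\label{L1}
\prod_eI_{n(e)}(z)\ \exp\Big\{-\frac\beta2\big[\na^*n,(-\Delta)^{-1}\na^*n\big]\Big\} .
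\ee
Here $\na^*$ is the adjoint of $\na$. There are two standard definitions of the dielectric constant:
\be\label{M1}
\eL\ =\ \frac\beta s,\qquad\quad\eT\ =\ 1+\beta\lim_{L\to\infty}L^{-2}E[M_L^2] .
\ee
By Theorem 1.1, the longitudinal constant $\eL$ is the factor by which the gas reduces the Coulomb energy of a macroscopic charge distribution. The transverse constant $\eT$ is given by the fluctuation formula for a sample with conducting walls. Thus the gas \eqref{L1} occupies the edges with an endpoint in $Q_L$, $\Delta$ is the Dirichlet Laplacian of $Q_L$, and $M_L$ is the sum of $n(e)$ over horizontal edges. Macroscopic electrostatics assumes that $\eL=\eT$.

\begin{theorem}
For all $\beta>0$ and $z\ge0$ the constants \eqref{M1} exist and satisfy $1\le\eL\le\eT\le1+\beta z$. There are $z_0>6$ and $\beta_0>32\pi^2$ such that the following hold.

\noindent{\rm(a)} Let $z\ge z_0$. Then $\eT\ge\beta z/3$ for all $\beta$, and there is $\beta_c(z)\in[1/2,\beta_0]$ with
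\be\label{N1}
\eL\ge\beta z/3\ \text{ for }\beta<\beta_c(z),\qquad\eL\le2\beta\ \text{ for }\beta\ge\beta_c(z) .
\ee

\noindent{\rm(b)} Let $\beta\ge\beta_0$. Then $\eL\le4$ for all $z$, and there is $z_c(\beta)\in(0,z_0]$ with
\be\label{O1}
\eT\le4\ \text{ for }z<z_c(\beta),\qquad\eT\ge\beta/8\pi^2\ \text{ for }z\ge z_c(\beta) .
\ee

\noindent{\rm(c)} Let $z\ge z_0$ and $\beta\ge\beta_c(z)$. Then for some $c>0$, as $|x|\to\infty$,
\be\label{P1}
\big\langle e^{i(\phi(x)-\phi(0))}\big\rangle\ge c|x|^{-3/(2\pi z)},\qquad e^{-\frac12\langle(\phi(x)-\phi(0))^2\rangle}\le|x|^{-1/4\pi+o(1)} .
\ee
\end{theorem}

\begin{rem}
At $\beta_c(z)$ the constant $\eL$ drops by a factor of at least $z/6$. By \eqref{E1} this is a singularity of the bulk free energy. At $z_c(\beta)$ the constant $\eT$ rises by a factor of at least $\beta/32\pi^2$. Beyond either transition $\eL<\eT$. By contrast, for $\beta z<1$ the theorem of Armstrong and Wu \cite{aw} on the Hessian of the surface tension gives $\eL=\eT$.
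\end{rem}

\begin{rem}
Conlon and Dabkowski \cite{cd} show that for convex actions and small charges the correlation in \eqref{H1} is within a constant factor of its Gaussian approximation. By \eqref{P1}, for unit charges in the dense cold gas that approximation does not even give the right exponent. A heuristic explanation is that dipoles join into long chains which screen integer charges, so that $\phi$ modulo $2\pi$ behaves as a second massless field. We do not prove this description. The constant $1/2$ in \eqref{J1} is not optimal, and we make no claim about $d\ge3$.
\end{rem}

At small activity the dipole gas has been analyzed by the renormalization group \cite{gk,by,dh}. Convexity methods \cite{ns,cs,cd} reach $\beta z<1$, and the extension to monotone potentials in \cite{bcs} reaches $\beta z\approx4.6$. Fr\"ohlich and Park \cite{fp} introduced Ginibre's method into the subject. Fr\"ohlich and Spencer \cite{fs1} proved that there is no screening at any activity, and found ordered phases for lattice dipoles with a hard core. We know of no earlier proof of a phase transition for the gas \eqref{K1}. For real gradient fields, Biskup and Koteck\'y \cite{bk} obtained a first order transition when $w$ is a suitable sum of two Gaussians.

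The closest results concern the limits $\beta=\infty$ and $z=\infty$, which are the rotator and the discrete Gaussian model. Chayes \cite{ch} proved a discontinuity of the stiffness for the first. For the second, Lammers \cite{lam} proved that the effective temperature jumps. The preprint \cite{oai} obtains Gaussian limits from free boxes, and the sharp alternative $s=0$ or $s\ge8\pi$. Theorem 1.1, which for us is a tool, is an analogue of those Gaussian limits, and spectral representations serve a similar purpose in \cite{dklm}. At $z=\infty$ one side of the transition is localized and $e^{i\phi(x)}=1$ identically. Neither fact holds at finite $z$, where both sides are massless. The new step which handles this is Theorem 1.3. The idea of combining the inequality of \cite{mmp} with an average over paths is due to Garban and Spencer \cite{gsp}.

\section{Proof of Theorem 1.1}
We begin by listing the Ginibre measures which we need. Since $\xi+\xi'$ and $\xi-\xi'$ have the same law, it is enough to test \eqref{A1} on trigonometric polynomials. Hence $\mu$ is Ginibre exactly when $\hat\mu(t+t')\hat\mu(t-t')$ is a positive semidefinite kernel. The class is therefore closed under independent products, linear images and weak limits. It contains the centered Gaussians. It also contains the law $e^{-z}I_n(z)$ on $\Z$, whose kernel is $e^{2z(\cos t\cos t'-1)}$.

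The class is closed under multiplication of the measure by $e^{-Q}$, with $Q$ a nonnegative quadratic form, and by $e^{z\cos X}$, with $z\ge0$. This follows from the identities
\[
Q(\xi)+Q(\xi')=\frac{Q(\xi+\xi')+Q(\xi-\xi')}2,\qquad\cos X+\cos X'=2\cos\frac{X+X'}2\cos\frac{X-X'}2,
\]
where $X'=X(\xi')$. In particular restrictions are Ginibre and \eqref{K1} is admissible. Letting $z\to\infty$ shows that centered discrete Gaussians on $\Z$ are Ginibre.

The inequalities in the next lemma are known in various forms \cite{gin,fp,mmp,rsd}.

\begin{lem}
Let $\mu$ be Ginibre, and let $X,\tilde X$ be real linear functions with finite exponential moments. Then
\be\label{A2}
E\cos X\ \ge\ e^{-EX^2/2},\qquad Ee^X\ \ge\ e^{EX^2/2},
\ee
\be\label{B2}
|Ee^{\tilde X+iX}|\ \le\ Ee^{\tilde X}\ E\cos X .
\ee
If the restriction to $\mathcal K$ exists, then \eqref{B1} holds and
\be\label{C2}
E_{\mathcal K}e^X\le Ee^X,\qquad E_{\mathcal K}X^2\le EX^2,\qquad E_{\mathcal K}\cos X\ge E\cos X .
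\ee
\end{lem}

\begin{proof}
The Schwarz inequality for the form \eqref{A1}, applied to the functions $\cos X$ and $1$, gives $(E\cos X)^4\le E\cos2X$. Hence $E\cos X\ge(E\cos2^{-k}X)^{4^k}$, and we let $k\to\infty$. The same argument with $\cosh$ completes \eqref{A2}.

Next we use the identity
\[
2\sin\frac{X+X'-c}2\,\sin\frac{X-X'-c}2\ =\ \cos X'-\cos(X-c),\qquad c\in\R .
\]
Taking $F=e^{\tilde X/2}\sin\frac{X-c}2$ in \eqref{A1} and optimizing in $c$ gives \eqref{B2}. Taking $F=e^{-\lambda|Y-y|^2/2}\sin\frac{X-c}2$ gives in the same way
\be\label{D2}
\big|E\big[e^{iX}e^{-\lambda|Y-y|^2}\big]\big|\ \le\ E_{\mu_\lambda}[\cos X]\ E\big[e^{-\lambda|Y-y|^2}\big],\qquad y\in\mathcal K^\perp .
\ee
In \eqref{B1} we have $Z=e^{iX_1}\Psi(Y)$ with $\Psi$ bounded and continuous. We put $X=X_1$ in \eqref{D2}, multiply by $(\lambda/\pi)^{\dim\mathcal K^\perp/2}|\Psi(y)|$, integrate over $y$ and let $\lambda\to\infty$. This proves \eqref{B1}, and with it the last inequality of \eqref{C2}.

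Finally, take $F=e^{-\lambda|Y-y|^2/2}\sinh(X/2)$ and integrate over $y$. We obtain $E_{\mu_\lambda}\cosh X\le E\cosh X$. Fatou's lemma gives the first inequality of \eqref{C2}. The second follows on replacing $X$ by $tX$ with $t\to0$.
\end{proof}

Let $v$ be the variance of the normalized weight $w$, and put $N_\Gamma(h)=\langle|[h,\na\phi]_\Gamma|^2\rangle_\Gamma$. If $\Gamma$ is a disjoint union of edge sets $\Gamma_i$, the law of $\na\phi$ on $\Gamma$ is a restriction of the product of the laws on the $\Gamma_i$. So \eqref{C2} gives
\be\label{E2}
\langle e^{[h,\na\phi]_\Gamma}\rangle_\Gamma\le\prod_i\langle e^{[h,\na\phi]_{\Gamma_i}}\rangle_{\Gamma_i},\qquad N_\Gamma(h)\le\sum_iN_{\Gamma_i}(h)\le v\sum_{e\in\Gamma}|h(e)|^2 ,
\ee
with $h$ real in the first inequality. For the same reason $\langle\cos X\rangle_\Gamma$ increases with $\Gamma$, while $\langle e^X\rangle_\Gamma$ and $\langle X^2\rangle_\Gamma$ decrease. Hence the limit $\langle\cdot\rangle$ exists and has the symmetries of the lattice, and these expectations converge to it.

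Let $\mathbb L$ be $\Z^2$ or its even sublattice. Suppose that $h(x+y)=e^{ik\cdot y}h(x)$ for $y\in\mathbb L$. Call $\Gamma$ a {\it tile} if the edges of $\Z^2$ can be partitioned into translates of $\Gamma$ by vectors of $\mathbb L$. By \eqref{E2} and the usual subadditive argument,
\be\label{F2}
N(h)\ :=\ \inf_{\text{tiles }\Gamma}\frac{2N_\Gamma(h)}{|\Gamma|}\ =\ \lim_{n\to\infty}\frac{2N_{\Gamma_n}(h)}{|\Gamma_n|}
\ee
for any tiles $\Gamma_n$ whose ratio of boundary to volume tends to zero. For fixed $k$, $\sqrt N$ is a seminorm. On constant $h$, $N$ is a quadratic form with the symmetries of the square. Hence $N(c)=s|c|^2$, and the limit \eqref{D1} exists and equals the infimum over $L$. The limit in \eqref{E1} is likewise an infimum. It is at least $s|c|^2/2$ by \eqref{A2}, and Taylor expansion at fixed $L$ gives the matching upper bound.

\begin{lem}
For each $\kappa>0$ there are $L,C$ and $\delta>0$ such that every $h:Q_L\to\R^2$ with $|h|\le\delta$ and mean $\bar h$ satisfies
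\be\label{G2}
\log\langle e^{[h,\na\phi]}\rangle_{Q_L}\ \le\ \tfrac12(s+\kappa)\|h\|_2^2+C\|h-\bar h\|_2^2 .
\ee
If $h_R\to H$ and $h_R$ is supported in a rectangle $U_R$ with sides $O(R)$, then
\be\label{H2}
\limsup_{R\to\infty}\ \log\langle e^{[h_R,\na\phi]}\rangle_{U_R}\ \le\ \tfrac12s\|H\|_2^2 .
\ee
\end{lem}

\begin{proof}
Choose $L$ so that $N_{Q_L}(c)\le(s+\kappa/2)L^2|c|^2$ for constant $c$. The left side of \eqref{G2} is $\frac12N_{Q_L}(h)+O(\|h\|_2^4)$. By \eqref{E2}, $N_{Q_L}(h)^{1/2}\le N_{Q_L}(\bar h)^{1/2}+\sqrt v\,\|h-\bar h\|_2$. This gives \eqref{G2}.

To prove \eqref{H2}, divide $U_R$ into translates of $Q_L$ and $O(LR)$ single edges, and use \eqref{E2}. Each single edge contributes $O(R^{-2})$. The sum over the squares of $\|h_R-\bar h_R\|_2^2$ tends to zero, since averaging on cells of side $L/R$ converges strongly to the identity in $L^2$.
\end{proof}

We need a lower bound on variances which matches \eqref{H2}. Let $d(k)=(e^{-ik_1}-1,e^{-ik_2}-1)$, so that $\na^*(e^{ik\cdot x}c)=(d(k)\cdot c)e^{ik\cdot x}$. If $d(k)\ne0$ and $d(k)\cdot c=0$, then $e^{ik\cdot x}c$ is the discrete curl of a plane wave. Its pairing with $\na\phi$ on $Q_L$ then reduces to $O(L)$ boundary edges, so $N(e^{ik\cdot x}c)=0$. It follows that there is a function $\Sigma$ with
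\be\label{I2}
N(e^{ik\cdot x}c)\ =\ |d(k)\cdot c|^2\,\Sigma(k),\qquad0\le|d(k)|^2\Sigma(k)\le v .
\ee
We claim that $\Sigma$ is the spectral density of $\phi$. That is, for $h$ with finite support and $\hat h(k)=\sum_xe^{-ik\cdot x}h(x)$,
\be\label{J2}
\langle|[h,\na\phi]|^2\rangle\ =\ \int_{[-\pi,\pi]^2}|d(k)\cdot\hat h(k)|^2\,\Sigma(k)\,\frac{dk}{(2\pi)^2} .
\ee
By \eqref{E2} the stationary field $\na\phi$ has a bounded spectral density. Its Fej\'er means in the direction $c$ are $L^{-2}\langle|[e^{ik\cdot x}c,\na\phi]_{Q_L}|^2\rangle$. They are at most $L^{-2}N_{Q_L}(e^{ik\cdot x}c)$, which converges boundedly to \eqref{I2}. The difference of the two has mean over $k$ equal to
\[
L^{-2}\sum_{x\in Q_L}\big\{\langle|c\cdot\na\phi(x)|^2\rangle_{Q_L}-\langle|c\cdot\na\phi(x)|^2\rangle\big\} ,
\]
and this tends to zero by monotone convergence in $\Gamma$. So the two limits agree almost everywhere, which is \eqref{J2}.

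\begin{proposition}
For $k\in\R^2$ outside three lines through the origin,
\be\label{K2}
\lim_{\delta\to0}\delta^2|k|^2\,\Sigma(\delta k)\ =\ s .
\ee
\end{proposition}

\begin{proof}
By \eqref{E2} and \eqref{F2} we have $N(e^{ik\cdot x}c)^{1/2}\le L^{-1}N_{Q_L}(c)^{1/2}+CL|k||c|$. Taking $c$ parallel to $\overline{d(k)}$, then $k\to0$ and $L\to\infty$, we find
\be\label{L2}
\limsup_{k\to0}|k|^2\Sigma(k)\ \le\ s .
\ee
So we may assume $s>0$.

For the lower bound we compute $N$ using two kinds of strip, of length $n$ and width $W$. The horizontal strip is $[0,n)\times[0,W)$, and its slices are its columns. Its pendant edges are independent of all other edges and may be ignored. The diagonal strip consists of the edges with both endpoints in $\{0\le x_1+x_2\le2n,\ 0\le x_1-x_2\le2W\}$. Its $j$th slice consists of the points $x_{j,l}=(j+l,j-l)$, $0\le l\le W$. Both strips are tiles, so in \eqref{F2} we may let $n\to\infty$ first and $W\to\infty$ second.

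In each case the transfer operator between consecutive slices, with $\phi$ taken modulo a constant on each slice, has a strictly positive and rapidly decaying kernel. The kernel is symmetric by reflection. By the Perron-Frobenius theorem the top eigenvalue is simple and strictly dominant. Away from the ends the slices therefore converge exponentially fast to a stationary reversible Markov chain $(a_j)$, with a transition operator $\Pi$ which has a spectral gap. If $f_j$ are the translates along the strip of a local linear function of $\na\phi$, it follows that
\be\label{M2}
\lim_{n\to\infty}\frac1n\Big\langle\Big|\sum_{j<n}e^{ipj}f_j\Big|^2\Big\rangle_{\rm strip}\ =\ S(p)\ :=\ \sum_{j\in\Z}e^{ipj}E[f_j\bar f_0] .
\ee

In the horizontal strip let $f_j$ be the sum of $\na_1\phi$ over column $j$, and put $b(a_0)=E[f_0|a_0]$. Reflection reverses the sign of $f_0$, so $E[f_0|a_1]=-b(a_1)$. Hence $E[f_jf_0]=-(b,\Pi^{j-1}b)$ for $j\ge1$. For $-1<\lambda<1$ we have
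\[
\sum_{j\ge1}(1-\cos pj)\lambda^{j-1}\ =\ \frac{(1+\lambda)(1-\cos p)}{(1-\lambda)(1-2\lambda\cos p+\lambda^2)}\ \ge\ 0 .
\]
The spectral theorem now gives $S(p)\ge S(0)$. Letting $W\to\infty$ we obtain $N(e^{ipx_1}\mathbf e_1)\ge N(\mathbf e_1)$, that is
\be\label{N2}
|e^{ip}-1|^2\,\Sigma(p,0)\ \ge\ s .
\ee

In the diagonal strip consecutive slices interact only through the diagonal between them. The transfer operator thus has the form $AA^*$, and $\Pi\ge0$. Write $p=k_1+k_2$ and $q=k_1-k_2\ne0$, and take
\[
f_j\ =\ \sum_{l<W}e^{iql}\{\phi(x_{j,l+1})-\phi(x_{j,l})\} .
\]
This is a centered function of $a_j$. So for a positive measure $\nu$ on $[0,1)$,
\[
S(p)=\int\frac{d\nu(\lambda)}{\alpha_\lambda(\tau)},\qquad\alpha_\lambda(\tau)=\frac{(1-\lambda)^2+\lambda\tau}{1-\lambda^2},\qquad\tau=2-2\cos p .
\]
Then $1/S$ is the infimum of $\int\alpha_\lambda(\tau)m(\lambda)^2d\nu$ over functions $m$ with $\int m\,d\nu=1$. It is therefore concave in $\tau$.

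We express each difference in $f_j$ through the two edges which lead to the next diagonal. Then $\sum_je^{ipj}f_j=[h,\na\phi]$, where $h$ is a sum of plane waves with wave vectors $k$ and $\tilde k=k+(\pi,\pi)$, and
\[
\na^*h\ =\ \tfrac12(e^{-iq}-1)\big(e^{ik\cdot x}+e^{i\tilde k\cdot x}\big) .
\]
Put $\tilde\Sigma(k)=4N(h)/|e^{iq}-1|^2$. Letting $W\to\infty$, we see that $1/\tilde\Sigma$ is a concave function of $\tau$ for fixed $q$. By \eqref{I2}, $|\tilde\Sigma(k)^{1/2}-\Sigma(k)^{1/2}|\le\Sigma(\tilde k)^{1/2}$, which is bounded for small $k$.

Now fix $k$ with $q\ne0$ and $p^2\ne q^2$, and let $k^0=(q,0)$. Choose $k'$ with the same $q$, and $0<\vartheta<1$, such that $q^2=\vartheta p^2+(1-\vartheta)p'^2$. Since $2|k|^2=p^2+q^2$, we have $|k^0|^2=\vartheta|k|^2+(1-\vartheta)|k'|^2$. Put $T_\delta(k)=1/(\delta^2\tilde\Sigma(\delta k))$. Concavity gives
\[
T_\delta(k^0)\ \ge\ \vartheta_\delta T_\delta(k)+(1-\vartheta_\delta)T_\delta(k'),\qquad\vartheta_\delta\to\vartheta\ \text{ as }\delta\to0 .
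\]
By \eqref{N2}, $\limsup T_\delta(k^0)\le|k^0|^2/s$. By \eqref{L2}, $\liminf T_\delta(k')\ge|k'|^2/s$. Hence $\limsup T_\delta(k)\le|k|^2/s$, and with \eqref{L2} this proves \eqref{K2}.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
We rescale $k$ by $R$ in \eqref{J2}. By \eqref{I2}, \eqref{K2} and dominated convergence, $\langle[h_R,\na\phi]^2\rangle\to s\|PH\|_2^2$. So \eqref{A2} gives
\[
\liminf_{R\to\infty}\log\langle e^{[h_R,\na\phi]}\rangle\ \ge\ \tfrac12s\|PH\|_2^2 .
\]
For $\chi\in C_c^\infty(\R^2)$ we may add the discrete curl of $\chi(\cdot/R)$ to $h_R$ without changing $[h_R,\na\phi]$. By \eqref{H2} the upper limit is thus at most $\frac12s\|H+\na^\perp\chi\|_2^2$. The infimum of this over $\chi$ is $\frac12s\|PH\|_2^2$. Replacing $h_R$ by $th_R$, $t\in\R$, we conclude that the Laplace transforms converge to that of the stated Gaussian.
\end{proof}

\section{Duality and charge correlations}
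The upper bound in \eqref{H1} is a version of the McBryan-Spencer bound \cite{ms}, with $s^*$ in place of the bare coefficient. We obtain it by applying Lemma 2.2 to the dual field.

\begin{proof}[Proof of Theorem 1.2]
By \eqref{J2},
\[
\langle(\phi(x)-\phi(0))^2\rangle\ =\ \int_{[-\pi,\pi]^2}|e^{ik\cdot x}-1|^2\,\Sigma(k)\,\frac{dk}{(2\pi)^2} .
\]
The function $|k|^2\Sigma(k)-s$ is bounded and tends to zero along almost every ray. In polar coordinates its contribution is seen to be $o(\log|x|)$. This proves \eqref{G1}, and the lower bound in \eqref{H1} follows from \eqref{A2}.

Let $\Lambda$ be a large square, and let $j(e)$, $e\in\Lambda$, be independent with density proportional to $w^*(2\pi j)$. Then $Ee^{itj(e)}=w(t)/w(0)$, so the characteristic function of $\na^*j$ is proportional to \eqref{C1}. Hence $\na^*j$ has a bounded continuous density $p$ on the functions with sum zero, and
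\be\label{A3}
\langle e^{i[\varrho,\phi]}\rangle_\Lambda\ =\ p(\varrho)/p(0) .
\ee
We take $\varrho=\rho(\delta_0-\delta_x)$. For $\gamma\in\R$ define
\[
a(y)=\gamma\{\ell(y)-\ell(y-x)\},\qquad\ell(y)=\max\Big\{\log\frac{|x|}{2+2|y|},\,0\Big\} .
\]
Then
\be\label{B3}
[a,\varrho]=2\gamma\rho\log|x|+O(1),\qquad\|\na a\|_2^2=4\pi\gamma^2\log|x|+O(1) .
\ee

Fix $\kappa>0$ and take $L,\delta$ from Lemma 2.2 for $w^*$. Partition the edges of the dual lattice into translates of $Q_L$. Call such a block regular if it meets the support of $\na a$ and is at distance at least $r_0$ from $0$ and $x$. We choose $r_0>L$, independent of $x$, so that $|\na a|\le\delta$ on regular blocks.

Restrict the law of $j$ to the subspace $\mathcal K$ where $\na^*j$ vanishes at every vertex enclosed by a regular block. On each regular block, $2\pi j$ is then the rotated gradient of a field with weight $w^*$. These fields and the remaining variables $j(e)$ are independent. We apply \eqref{G2} with $h$ equal to the rotation of $\na a/2\pi$. The sum of $\|h-\bar h\|_2^2$ over the blocks is $O(1)$, and $\na a$ is nonzero on only $O(1)$ remaining edges. Thus
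\be\label{C3}
\log E_{\mathcal K}e^{[a,\na^*j]}\ \le\ \frac{s^*+\kappa}{8\pi^2}\|\na a\|_2^2+O(1) .
\ee

Under $E_{\mathcal K}$ the density $p_{\mathcal K}$ of $\na^*j$ is proportional to $p$, on a subspace of some dimension $m$ which contains $\varrho$. Its Fourier transform is positive by \eqref{A2}, and hence integrable. Fourier inversion and \eqref{B2} give
\[
p_{\mathcal K}(\varrho)e^{[a,\varrho]}\ \le\ \int\big|E_{\mathcal K}e^{[a+it,\na^*j]}\big|\,\frac{dt}{(2\pi)^m}\ \le\ p_{\mathcal K}(0)\,E_{\mathcal K}e^{[a,\na^*j]} .
\]
Combining this with \eqref{A3}-\eqref{C3}, we have uniformly in large $\Lambda$ that
\[
\log\langle e^{i[\varrho,\phi]}\rangle_\Lambda\ \le\ \Big\{-2\gamma\rho+\frac{(s^*+\kappa)\gamma^2}{2\pi}\Big\}\log|x|+O(1) .
\]
We choose $\gamma=2\pi\rho/(s^*+\kappa)$. Comparison with the lower bound gives $s(s^*+\kappa)\ge4\pi^2$. Letting $\kappa\to0$ completes the proof.
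\end{proof}

For the dipole gas \eqref{K1} we have $j=n+\zeta$. Here $n$ has the law $e^{-z}I_n(z)$, with variance $z$, and $\zeta$ is an independent Gaussian with variance $1/\beta$. Thus
\be\label{D3}
w^*(t)\ \propto\ \sum_{n\in\Z}I_n(z)\exp\Big[-\frac{\beta(t-2\pi n)^2}{8\pi^2}\Big] ,
\ee
and $w^*$ is admissible.

\begin{proposition}
For the dipole gas, $\eT=\beta s^*/4\pi^2$ and $1\le\eL\le\eT\le1+\beta z$. The function $\beta\mapsto s$ is nondecreasing and right continuous, and so is $z\mapsto s^*$.
\end{proposition}

\begin{proof}
Take $j=n+\zeta$ on the edges with an endpoint in $Q_L$, and restrict to $\na^*j=0$ on $Q_L$. Then $n$ has the law \eqref{L1}. The constant field $\mathbf e_1$ is orthogonal to the gradients of functions supported in $Q_L$. So $[\mathbf e_1,\zeta]$ remains an independent Gaussian, and
\[
E[\mathbf e_1,j]^2\ =\ E[M_L^2]+L(L+1)/\beta .
\]
On the other hand, $2\pi j$ is the rotated gradient of the field with weight $w^*$ on a square of the dual lattice. Hence $L^{-2}E[\mathbf e_1,j]^2\to s^*/4\pi^2$, which gives the formula for $\eT$.

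The inequality $\eL\le\eT$ is $ss^*\ge4\pi^2$. By \eqref{E2}, $s^*\le4\pi^2(z+1/\beta)$. From \eqref{D3} we have $w^*(t)\ge w^*(0)e^{-\beta t^2/8\pi^2}$. Differentiating twice at $t=0$ gives $s\le v\le\beta$.

We can lower $\beta$ by adjoining an independent Gaussian variable to each edge and restricting it to equal $\na\phi(e)$. We can lower $z$ in \eqref{D3} by writing $n$ as a sum of two independent variables of the same type and restricting one of them to be zero. So monotonicity follows from \eqref{C2}. Finally, $s$ and $s^*$ are infima over $L$ of continuous functions of $(\beta,z)$. They are therefore upper semicontinuous, and right continuity follows.
\end{proof}

\section{Comparison with rotators and the phase transitions}
We first record how domination is used. Suppose $w$ dominates $w'$, and consider a finite graph with weight $w'$ on some edges and $w$ on the others. On the former edges we introduce the variables $n$ of \eqref{I1}. The joint law of $(\na\phi,n)$ is a restriction of a product of Ginibre measures, so it is Ginibre. Restricting further to $n=0$ replaces $w'$ by $w$. By \eqref{C2}, this replacement can only increase $\langle\cos X\rangle$.

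To prove Theorem 1.3 we place a rotator model in the upper half plane and binary trees of free boxes in the lower half plane. If $s$ is small, a tree transmits the phase $e^{i\phi}$ from its leaves to a macroscopic average of $\phi$ at its root. Slow decay for the rotator then forces slow decay for these averages, and we compare this with Theorem 1.1.

We call an interval of integers $I=[a2^j,(a+1)2^j)$ dyadic. Let $\Phi_I$ be the average of $\phi$ over $I\times\{1-|I|\}$. For $|I|=2^j\ge2$, put
\be\label{A4}
U_I=I\times[1-|I|,\,1-|I|/2),\qquad\varphi_j=\langle\cos(\Phi_{I'}-\Phi_I)\rangle_{U_I} ,
\ee
where $I'$ is either half of $I$. By symmetry the choice of half does not matter. The edge sets $U_I$ are disjoint from each other and from the edges with both endpoints in $\{x_2\ge0\}$.

\begin{lem}
If $s<1/2$, there is a constant $C$ such that
\be\label{B4}
\prod_{i=\max(j,1)}^l\varphi_i^{-2}\ \le\ Ce^{5(l-j)/12},\qquad0\le j\le l .
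\ee
\end{lem}

\begin{proof}
Let $|I|=2^i=2R$ and let $I'$ be the right half. We define a flow $h_R$ on $U_I$. The $b$th row of vertical edges, $1\le b\le R$, carries $(1+b/R)/2R$ per edge in the right half and $(1-b/R)/2R$ per edge in the left half. Each horizontal edge leaving the $a$th column, $1\le a\le2R$, carries $\min(a,2R-a)/2R^2$. Then $[h_R,\na\phi]=\Phi_{I'}-\Phi_I$. After a translation $h_R\to H$, where on $[-1,1]\times[0,1]$
\[
H(y)=\tfrac12\big(1-|y_1|,\ 1+y_2\operatorname{sgn}y_1\big),\qquad\|H\|_2^2=\tfrac16+\tfrac23=\tfrac56 .
\]
By \eqref{H2} and the second inequality of \eqref{A2}, the variance $v_i$ of $\Phi_{I'}-\Phi_I$ in $U_I$ satisfies $\limsup v_i\le5s/6<5/12$. The first inequality of \eqref{A2} gives $\varphi_i>0$ and $\varphi_i^{-2}\le e^{v_i}$ for every $i$. This proves \eqref{B4}.
\end{proof}

As $\delta\to0$, the field with weight $u_\delta$ on a finite graph converges modulo $2\pi$ to the rotator model with weight $u$. By \S2 the limit $g_u$ therefore exists, is nonnegative, and does not depend on the choice of origin. We identify $x\in\Z$ with $(x,0)$, and for intervals $A,B$ we put
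\be\label{C4}
G(A,B)=\frac1{|A||B|}\sum_{x\in A,\,y\in B}g_u(x-y),\qquad\chi_j=G\big([0,2^j),[0,2^j)\big) .
\ee

\begin{proposition}
Let $w,w_0$ be admissible, and assume $w$ dominates $w_0u^2$. Then $\langle\cos(\phi(x)-\phi(0))\rangle\ge g_u(x)$ for $x\in\Z^2$. If $s<1/2$ and $A,B$ are distinct dyadic intervals of length $2^l$, then with the constant $C$ of \eqref{B4},
\be\label{D4}
G(A,B)\ \le\ C\,\langle\cos(\Phi_A-\Phi_B)\rangle\sum_{j=0}^l\Big(\frac{e^{5/12}}2\Big)^{l-j}\chi_j .
\ee
\end{proposition}

\begin{proof}
Let $\Lambda$ be the set of edges with both endpoints in a large square centered at the origin. Let $\Lambda^+$ be the part of $\Lambda$ in $\{x_2\ge0\}$. Consider the Ginibre measure under which the following are independent:
\begin{itemize}
\item a field $\phi^I$ with weight $w$ on $U_I$, for each dyadic $I\subset A\cup B$ with $2\le|I|\le2^l$;
\item a field $\theta$ with weight $u_\delta$ on $\Lambda$;
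\item a variable with density $w_0$ for each edge of $\Lambda^+$, and a variable with density $u_\delta$ for each edge of $\Lambda$ on the axis $x_2=0$.
\end{itemize}
Let $\Gamma$ be the union of $\Lambda^+$ and these $U_I$. Let $\mathcal K$ be the subspace on which all the variables come from a single field $\phi$ on $\Gamma$. This means that $\na\phi^I=\na\phi$ on $U_I$, that $\theta(x_1,x_2)=\phi(x_1,|x_2|)$ up to a constant, and that each additional variable equals $\na\phi$ on its edge. Under $E_{\mathcal K}$ the field $\phi$ has weight $w_0u_\delta^2$ on $\Lambda^+$ and weight $w$ on the $U_I$. By domination and monotonicity in $\Gamma$,
\be\label{E4}
\lim_{\delta\to0}E_{\mathcal K}\cos X\ \le\ \langle\cos X\rangle
\ee
for each linear function $X$ of $\na\phi$ on $\Gamma$. For the first assertion we may assume $x_2\ge0$. It then follows from \eqref{E4} and \eqref{C2}, applied to $\theta(x)-\theta(0)$.

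For $x\in A$ let $\{x\}=I_0\subset I_1\subset\dots\subset I_l=A$ be the dyadic intervals which contain $x$. Put
\[
S_x\ =\ \sum_{j=1}^l\big(\Phi_{I_{j-1}}-\Phi_{I_j}\big)(\phi^{I_j}) ,
\]
and define $S_y$ for $y\in B$ in the same way. The terms are independent, so $Ee^{\pm iS_x}=\varphi:=\varphi_1\cdots\varphi_l$. On $\mathcal K$ the sum telescopes to $\phi(x)-\Phi_A$. Hence all the linear functions
\[
\theta(x)-S_x-\theta(y)+S_y,\qquad x\in A,\ y\in B,
\]
equal $\Phi_A-\Phi_B$ on $\mathcal K$. We may therefore apply \eqref{B1} to $Z=Z_A\overline{Z_B}$, where
\[
Z_A\ =\ \frac1{\varphi|A|}\sum_{x\in A}e^{i(\theta(x)-S_x)} .
\]
Together with the Schwarz inequality this gives
\be\label{F4}
|E[Z_A\overline{Z_B}]|\ \le\ E_{\mathcal K}[\cos(\Phi_A-\Phi_B)]\ \big(E|Z_A|^2\,E|Z_B|^2\big)^{1/2} .
\ee
We let $\delta\to0$ and then let $\Lambda$ increase to $\Z^2$. By independence the left side tends to $G(A,B)$.

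It remains to bound $E|Z_A|^2$. Let $x,y\in A$, and let $2^j$ be the length of the smallest dyadic interval containing both. In $S_y-S_x$ the terms with index above $j$ cancel. The terms with index below $j$ belong to distinct boxes. Thus
\[
\varphi^{-2}\big|Ee^{i(S_y-S_x)}\big|\ \le\ \varphi^{-2}\prod_{1\le i<j}\varphi_i^2\ \le\ Ce^{5(l-j)/12}
\]
by \eqref{B4}. Since $g_u\ge0$, the sum of $|A|^{-2}g_u(x-y)$ over such pairs is at most $2^{j-l}\chi_j$. So the limit of $E|Z_A|^2$ is at most $C\sum_j(e^{5/12}/2)^{l-j}\chi_j$, and the same holds for $B$. Now \eqref{D4} follows from \eqref{E4} and \eqref{F4}.
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
Assume $s<1/2$, and fix $\eta<\eta'<1/4$. By hypothesis $2^{\eta'n}\chi_n\to\infty$. Hence there are infinitely many $n$ for which
\be\label{G4}
\chi_j\ \le\ 2^{\eta'(n-j)}\chi_n,\qquad0\le j\le n .
\ee
Fix $J=2^m$. For such an $n>m$, divide $[0,2^n)$ into dyadic intervals $A_1,\dots,A_J$ of length $R=2^l$, where $l=n-m$. Since $e^{5/12}2^{\eta'-1}<0.91$, the sum in \eqref{D4} is at most $12J^{\eta'}\chi_n$. Also $G(A_a,A_a)=\chi_l\le J^{\eta'}\chi_n$. Now $\chi_n$ is the average of $G(A_a,A_b)$ over $a,b$. Dividing by $\chi_n$ we obtain
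\be\label{H4}
1\ \le\ CJ^{\eta'}\Big\{\frac1J+\frac1{J^2}\sum_{a\ne b}\langle\cos(\Phi_{A_a}-\Phi_{A_b})\rangle\Big\} ,
\ee
with $C$ independent of $n$ and $J$.

We can write $\Phi_{A_a}-\Phi_{A_b}=[h_R,\na\phi]$ with $h_R\to H$. To do so, use vertical flows to spread each of the two unit charges uniformly over the square of side $R$ above its segment, and join the squares by a horizontal flow. Then $\|PH\|_2^2$ is the Coulomb energy of opposite unit charges, distributed uniformly on two unit segments at offset $|a-b|$. This energy is $\pi^{-1}\log|a-b|+O(1)$. By Theorem 1.1,
\[
\lim_{n\to\infty}\langle\cos(\Phi_{A_a}-\Phi_{A_b})\rangle\ \le\ C|a-b|^{-s/2\pi} .
\]
Since $s/2\pi<1$, \eqref{H4} yields $1\le CJ^{\eta'-s/2\pi}$. Letting $J\to\infty$ shows that $s\le2\pi\eta'$, and we let $\eta'\to\eta$.
\end{proof}

To apply Theorem 1.3 we need the following theorem of Fr\"ohlich and Spencer \cite{fs2}, stated in this form in \cite[Theorem 1.5]{gse}. The limit with free boundary conditions is the unique translation invariant Gibbs state \cite{bfl,mmp}; see \cite[\S2.1]{pw} for the Villain case.

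\begin{theorem}
Let $u(t)=e^{b\cos t}$ or $u(t)=\sum_{n\in\Z}e^{-b(t-2\pi n)^2/2}$. For each $\kappa>0$ and all sufficiently large $b$, there is $c>0$ such that $g_u(x)\ge c(1+|x|)^{-(1+\kappa)/2\pi b}$ for all $x\in\Z^2$.
\end{theorem}

\begin{proof}[Proof of Theorem 1.4]
The first assertion is contained in Proposition 3.1.

The weight \eqref{K1} equals $w_0u^2$, with $w_0$ Gaussian and $u(t)=e^{(z/2)\cos t}$. By Theorem 4.1 there is $z_0>6$ such that for $z\ge z_0$ Theorem 1.3 applies with $\eta=3/(2\pi z)$. Its first assertion gives the first inequality of \eqref{P1}, for every $\beta$. Comparison with the upper bound in \eqref{H1} shows that $2\pi/s^*\le\eta$. Together with \eqref{J1} this gives
\be\label{I4}
s^*\ge\frac{4\pi^2z}3\quad\text{and}\quad s\notin\Big(\frac3z,\frac12\Big),\qquad z\ge z_0,\ \beta>0 .
\ee

Next we treat the dual weight \eqref{D3}. Let $b=\beta/12\pi^2$, and consider the measure on $\R\times\Z^3$ with density
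\[
I_{n_0}(z)\exp\Big[-\frac b2\sum_{i=0}^2(t-2\pi n_i)^2\Big] .
\]
It is Ginibre, as one sees by inserting the factor $e^{-\delta(t^2+n_1^2+n_2^2)}$ and letting $\delta\to0$. The law of $(t,n_1-n_0,n_2-n_0)$ shows that $w^*$ dominates $w_0u^2$, where now
\[
w_0(t)=\sum_nI_n(z)e^{-b(t-2\pi n)^2/2},\qquad u(t)=\sum_ne^{-b(t-2\pi n)^2/2} .
\]
The weights $w_0$ and $u_\delta$ are admissible for the same reason. By Theorem 4.1 there is $\beta_0>32\pi^2$ such that for $\beta\ge\beta_0$ Theorem 1.3 applies to $w^*$ with $\eta=8\pi/\beta$. We argue as for \eqref{I4}, with $w$ and $w^*$ interchanged, and obtain
\be\label{J4}
s\ge\frac\beta4\quad\text{and}\quad s^*\notin\Big(\frac{16\pi^2}\beta,\frac12\Big),\qquad\beta\ge\beta_0,\ z\ge0 .
\ee

For $z\ge z_0$ let $\beta_c(z)=\inf\{\beta:s\ge1/2\}$. We have $\beta_c\ge1/2$ since $s\le\beta$, and $\beta_c\le\beta_0$ by \eqref{J4}. By Proposition 3.1, $s\ge1/2$ for all $\beta\ge\beta_c$. By \eqref{I4}, $s\le3/z$ for $\beta<\beta_c$. Since $\eL=\beta/s$ and $\eT=\beta s^*/4\pi^2$, this proves (a). The second inequality of \eqref{P1} now follows from \eqref{G1}, which proves (c).

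For $\beta\ge\beta_0$ let $z_c(\beta)=\inf\{z:s^*\ge1/2\}$. We have $z_c>0$ since $s^*\le4\pi^2(z+1/\beta)$, and $z_c\le z_0$ by \eqref{I4}. By Proposition 3.1, $s^*\ge1/2$ for $z\ge z_c$. By \eqref{J4}, $s^*\le16\pi^2/\beta$ for $z<z_c$. This proves (b).
\end{proof}

\end{document}
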